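\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Sufficiency of Knapp Examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Knapp examples determine the norm of the Fourier extension operator
from $L^p$ to $L^q(B_R)$, up to a factor $R^\eps$, whenever $p\le 2$ and $q$ is an even integer.
This holds for smooth submanifolds of any dimension and codimension and for semialgebraic measures,
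with no assumption on curvature.
It is a special case of a theorem on $L^r$ norms of convolutions, valid for all real $r\ge2$.
The proof rests on a volume bound for approximate fibers of the Gauss map.
Several examples are worked out.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\mu$ be a finite measure on $\rr^n$, let $B_R$ be the ball of radius $R\ge2$ about the origin,
and let $A_{p,q}(R)$ be the norm of the extension operator
$$
L^p(\mu)\rightarrow L^q(B_R),\quad f\mapsto \widehat{f\mu}(x)=\int e^{ix\cdot\xi}f(\xi)\,d\mu(\xi).
$$
By a \emph{box} we mean a rectangular parallelepiped $M$ of any orientation, centered at the origin.
We write $|M|$ for its volume and put $\mu[M]=\sup_a\mu(a+M)$.
If $f$ is the indicator function of $a+M$, then $|\widehat{f\mu}|\ge\mu(a+M)/2$ on a fixed small multiple
of the dual box. This is Knapp's example, and it gives
\begin{equation}\label{knapp}
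A_{p,q}(R)\gtrsim K_{p,q}(R):=\sup_M\ \mu[M]^{1/p'}|M|^{-1/q},
\end{equation}
where $M$ ranges over boxes with all sides at least $1/R$.

For the sphere and $p=2$, the Stein--Tomas theorem \cite{To} says that there is no other obstruction.
Oberlin \cite{O1,O2} introduced the inequality $\mu[M]\lesssim|M|^\alpha$ as a notion of curvature for general measures,
and Gressman \cite{G} related it to affine geometry in arbitrary codimension.
It is natural to ask whether Knapp examples always decide $L^2$ restriction.
They do for curves of finite type \cite{C}, for convex hypersurfaces of finite type \cite{I},
and, by the work of Ikromov and M\"uller \cite{IM}, for analytic surfaces of finite type in $\rr^3$;
see also \cite{IL,O3,L}.
For a general submanifold of $\rr^n$ we know of no answer in the literature, even for $q=4$.

We answer the question for every even $q$, in the following class of measures.

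\begin{defn}\label{admissible}
A non-zero measure on $\rr^n$ is \emph{admissible} if it is the push-forward of $|w(t)|^\gamma dt$, $\gamma\ge0$,
under a map $\Phi:[0,1]^d\rightarrow\rr^n$, where $\Phi$ and the real function $w$
are either both $C^\infty$, or both bounded and semialgebraic.
\end{defn}

\begin{thm}\label{mainrestr}\
\begin{enumerate}
\item If $\mu$ is admissible, $1\le p\le2$, and $q$ is a positive even integer, then
$$A_{p,q}(R)\le C_\eps R^\eps K_{p,q}(R)\quad\text{for every }\eps>0.$$
\item Let $S\subset\rr^n$ be a smooth submanifold with surface measure $\sigma$.
Let $\alpha$ be the supremum of all $\beta$ such that $\sigma[M]\lesssim|M|^\beta$ for boxes of volume at most $1$,
and suppose that $\alpha>0$.
Then for every compact $S_0\subseteq S$ the extension operator is bounded from $L^2(S_0,\sigma)$ to $L^q(\rr^n)$
for all $q>2\lceil1/\alpha\rceil$.
\end{enumerate}
\end{thm}

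If $S_0=S$, Knapp's example rules out $q<2/\alpha$.
So the critical $L^2$ restriction exponent of a compact submanifold lies in $[2/\alpha,\,2/\alpha+2)$,
and it equals $2/\alpha$ when $1/\alpha$ is an integer.

By Plancherel's theorem, part (i) concerns the $L^2$ norm of a convolution.
We deduce it in \S\ref{measures} from a result in which neither the exponent nor the number of factors is subject to a parity condition.
Put $\varphi_R=R^n\one_{[0,1/R]^n}$.

\begin{thm}\label{mainconv}
Let $\mu_1,\ldots,\mu_k$ be admissible, $1\le p_j\le2$, and $2\le r\le\infty$.
The best constant $A(R)$ in
$$
\|f_1\mu_1*\cdots*f_k\mu_k*\varphi_R\|_{L^r(\rr^n)}\le A(R)\prod_j\|f_j\|_{L^{p_j}(\mu_j)}
$$
satisfies $cK(R)\le A(R)\le C_\eps R^\eps K(R)$, where
$$
K(R)=\sup_M\ |M|^{-1/r'}\prod_j\mu_j[M]^{1/p_j'}
$$
and $M$ ranges over boxes with all sides at least $1/R$.
\end{thm}

For semialgebraic data, $C_\eps$ depends on the measures only through $d$, $\gamma$, the complexity and the sup norms
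of $\Phi$ and $w$, and a lower bound for the total mass.
Estimates of this kind occur in the theory of dispersive equations \cite{Ta}.
For $r=\infty$ they are known, without the factor $R^\eps$, under transversality hypotheses \cite{BCW,BHT,BBBCF}.

The proof, given in \S\ref{general}, has two steps.
Arbitrary test sets are first replaced by semialgebraic ones (Theorem~\ref{testing}).
This step repeats a two-ends reduction, as in \cite{TW}, for a sequence of exponents,
and compares fibers as in the Larsen--Pink inequality \cite{HW}.
A counting problem of the same type for algebraic varieties is posed in \cite{Sl},
and reductions from measurable sets to algebraic tests are also studied in \cite{F}.
We claim no priority for this step, but prove it in full.
Semialgebraic sets are then localized to boxes (Proposition~\ref{localization}).
This step begins with the classical use of the Cauchy--Schwarz inequality on the fibers of the addition map.
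Its main ingredient is Lemma~\ref{gauss}, a quantitative counterpart of the linearity of generic fibers of the Gauss map \cite{GH}.
Our use of semialgebraic sections together with B\'ezout's bound is in the spirit of \cite{KR};
see \cite{BGZZ} for a related use of stationary sets.

We rely on positivity of convolution, and we do not settle the $L^2$ restriction problem for exponents $q$ that are not even.
It would be interesting to know whether Theorem~\ref{mainrestr}(i) holds for all $q\ge2$.

Examples are collected in \S\ref{examples}.
One of them is the graph of the cross product,
$$
\{(a,b,a\times b):\ a,b\in\rr^3\}\subset\rr^9.
$$
Its second fundamental form is degenerate in every normal direction, and the Stein--Tomas argument gives only $q\ge5$.
The critical exponent turns out to be $4$.
We also prove, in every dimension, the convolution inequality predicted by the affine Stein--Tomas conjecture for hypersurfaces.

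\section{Convolutions on General Semialgebraic Sets}\label{general}

\subsection{Brief Survey of Semialgebraic Volumes}\label{survey}

A subset of $\rr^d$ has \emph{complexity} at most $D$ if it is a Boolean combination of sign conditions on
at most $D$ polynomials of degree at most $D$. The complexity of a map is that of its graph.
The word ``bounded'' and the symbols $\lesssim$, $\approx$, $O(\cdot)$ allow dependence on dimensions, exponents,
small parameters such as $\eps$, and the complexity of the data,
but not on $R$ or on the coefficients of the polynomials.
We use the following standard facts, see \cite{BCR,YC}.
\begin{enumerate}
\item Applying a fixed first order formula to sets of bounded complexity gives a set of bounded complexity.
A surjective semialgebraic map has a section of bounded complexity.
A semialgebraic map on a subset of $\rr^d$ is $C^2$ on an open set of bounded complexity
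whose complement in the domain has measure zero.
\item A set of bounded complexity has $O(1)$ connected components.
\item A set of bounded complexity and dimension at most $l$ in a ball of radius $O(1)$
has $l$-dimensional Hausdorff measure $O(1)$.
\end{enumerate}

Let $Q=[-1,1]^d$, the dimension being clear from the context.
For a bounded set $S$, let $N(S)$ be the number of \emph{unit cubes} $a+[0,1)^d$, $a\in\zz^d$, that meet $S$.
Then $N(S)\approx N(S+tQ)\approx|S+tQ|$ for every fixed $t>0$.

\begin{defn}
A \emph{cell} is the image of $(0,1)^d$ under a map
$$
\Phi(u)=\bigl(g_1+h_1u_1,\ g_2(u_1)+h_2u_2,\ \ldots,\ g_d(u_1,\ldots,u_{d-1})+h_du_d\bigr),
$$
where the $g_i$ are semialgebraic and the $h_i$ are positive constants.
Its complexity is that of $\Phi$.
We write $v(S)$ for the supremum of the volumes of cells contained in $S$, with $v(S)=0$ if there are none.
\end{defn}

The map $\Phi$ is injective and multiplies volumes by $h_1\cdots h_d$.
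A semialgebraic set $S$ contains a cell with given $h_i$ if and only if
$$
\exists g_1\,\forall u_1\in(0,1)\ \ldots\ \exists g_d\,\forall u_d\in(0,1):\quad(g_1+h_1u_1,\ldots,g_d+h_du_d)\in S.
$$
So if $S_y$ is a semialgebraic family of bounded sets, $v(S_y)$ is a semialgebraic function of $y$ of bounded complexity.

\begin{lem}\label{cells}
Let $S\subseteq RQ$ have bounded complexity and fix $A>0$.
Up to a set of measure $O(R^{-A})$, $S$ is a union of $O((\log R)^d)$ cells of bounded complexity contained in $S$.
In particular,
\begin{equation}\label{volume}
v(S)\le|S|\lesssim(\log R)^dv(S)+R^{-A}.
\end{equation}
\end{lem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial.
Each fiber $S_t\subset\rr$, $t\in\rr^{d-1}$, has $O(1)$ components.
Components of length at most $2R^{-A-d}$ contribute measure $O(R^{-A})$.
For a power of two $h\in[R^{-A-d},2R]$, let $S_{i,h}$ be the set of $t$ such that the $i$-th component of $S_t$
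has length in $[h,2h)$. If its endpoints are $a(t)<b(t)$, its interior is the union of $(a(t),a(t)+h)$ and $(b(t)-h,b(t))$.
Cover $S_{i,h}$ by cells, with $A+2$ in place of $A$.
Over each of them the two families of intervals form two cells in $S$.
\end{proof}

\begin{lem}\label{levels}
Let $\pi:\rr^d\rightarrow\rr^n$ be a fixed linear map and let $Z\subseteq RQ$ have bounded complexity.
Then $\pi Z$ is a disjoint union of $O(\log R)$ sets $Y$ of bounded complexity such that
$$
N(Z\cap\pi^{-1}Y')\lesssim(\log R)^d\,N(Z)\,\frac{N(Y')}{N(Y)}\quad\text{for every }Y'\subseteq Y.
$$
\end{lem}

\begin{proof}
For $y\in\pi Z$ put $Z_y=Z\cap\pi^{-1}(y+Q)$ and $\psi(y)=v(Z_y+Q)\ge1$.
By \eqref{volume}, $\psi(y)\lesssim N(Z_y)\lesssim(\log R)^d\psi(y)$.
Take for $Y$ the non-empty sets $\{s\le\psi<2s\}$, where $s$ is a power of two.
Choosing a point of $Y'$ in each unit cube that meets $Y'$, we get $N(Z\cap\pi^{-1}Y')\lesssim(\log R)^dsN(Y')$.
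On the other hand, $Y$ contains $\gtrsim N(Y)$ points $y$ so far apart that no unit cube meets two of the sets $Z_y$.
Hence $sN(Y)\lesssim N(Z)$.
\end{proof}

\subsection{Semialgebraic Test Sets}\label{testsets}

In this subsection we fix linear maps $\pi_1,\ldots,\pi_m:\rr^d\rightarrow\rr^n$ and numbers $c_1,\ldots,c_m\ge0$.
We also fix a positive integer $J$ and put $\rho=J^{-2}$.
The letter $Z$ denotes a non-empty semialgebraic subset of $RQ$, and $E$ a non-empty subset of $Z\cap\zz^d$.

\begin{defn}
$Z$ is \emph{regular} if for all $j$ and all bounded $Y\subset\rr^n$,
$$
N(Z\cap\pi_j^{-1}Y)\le R^\rho N(Z)\,N(Y)/N(\pi_jZ).
$$
$E$ is \emph{$(\lambda,D)$-spread} in $Z$ if for all non-empty $Z'\subseteq Z$ of complexity at most $D$,
$$
\#(E\cap Z')\le R^\rho\bigl(N(Z')/N(Z)\bigr)^\lambda\,\#E.
$$
\end{defn}

\begin{lem}\label{extract}
Given $0<\lambda\le1$, an integer $D$ and a function $F:\mathbb N\rightarrow\mathbb N$,
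there is an integer $D^\dagger$ with the following property for all large $R$.
If $Z$ has complexity at most $D$, then for every $E$ there is a regular set $Z'\subseteq Z$,
of complexity at most some $D'\le D^\dagger$, such that $E\cap Z'$ is $(\lambda,F(D'))$-spread in $Z'$ and
\begin{equation}\label{large}
\#(E\cap Z')\ge R^{-\rho}\bigl(N(Z')/N(Z)\bigr)^\lambda\,\#E.
\end{equation}
\end{lem}

\begin{proof}
Put $\eta=\rho\lambda/3$ and $\phi(W)=\#(E\cap W)/N(W)^\lambda$.
Let $D_0=D$. Given $D_t$, let $D_t'\ge D_t$ bound the complexity of $W\cap\bigcap_j\pi_j^{-1}Y_j$,
where $W$ has complexity at most $D_t$ and $Y_j$ is one of the sets given by Lemma~\ref{levels} for $W$ and $\pi_j$.
Put $D_{t+1}=\max\{D_t',F(D_t')\}$.

Start with $W_0=Z$. As long as it is possible, choose a non-empty $W_{t+1}\subseteq W_t$ of complexity at most $D_{t+1}$
with $\phi(W_{t+1})>R^\eta\phi(W_t)$.
These values of $\phi$ lie between $(3R)^{-d}$ and $(3R)^d$,
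so the process stops at some $W=W_t$ with $t=O(1/\eta)$.
For large $R$ we can choose the sets $Y_j$ of Lemma~\ref{levels} so that
$$
Z'=W\cap\bigcap_j\pi_j^{-1}Y_j\quad\text{satisfies}\quad\#(E\cap Z')\ge R^{-\eta}\,\#(E\cap W).
$$
Put $D'=D_t'$. We have $\phi(Z')\ge R^{-\eta}\phi(W)\ge R^{-\eta}\phi(Z)$, which gives \eqref{large}.
If $Z''\subseteq Z'$ has complexity at most $F(D')$, then $\phi(Z'')\le R^\eta\phi(W)\le R^{2\eta}\phi(Z')$,
so $E\cap Z'$ is spread.
Finally, $\phi(Z')\le R^\eta\phi(W)$ implies $N(W)\le R^{2\eta/\lambda}N(Z')$.
Since $\pi_jZ'\subseteq Y_j$, Lemma~\ref{levels} applied to $Y\cap Y_j$ gives
$$
N(Z'\cap\pi_j^{-1}Y)\le R^\eta N(W)\frac{N(Y)}{N(Y_j)}\le R^\rho N(Z')\frac{N(Y)}{N(\pi_jZ')}.
$$
Thus $Z'$ is regular.
\end{proof}

\begin{thm}\label{testing}
Let $\eps>0$ and let $Z\subseteq RQ$ have bounded complexity.
For every non-empty $E\subseteq Z\cap\zz^d$ there is a non-empty set $Z'\subseteq Z$ of bounded complexity such that
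$$
\frac{\#E}{\prod_j(\#\pi_jE)^{c_j}}\lesssim R^\eps\,\frac{N(Z')}{\prod_jN(\pi_jZ')^{c_j}}.
$$
\end{thm}

\begin{proof}
For bounded $R$ we can take $Z'$ to be a point, so assume that $R$ is large.
In this proof logarithms and Shannon entropies $H$ are taken to base $R$.
Let $X$ be a uniformly distributed random point of $E$, and put
$$
\delta(E)=H(X)-\sum_jc_jH(\pi_jX),\qquad\Delta(Z)=\log N(Z)-\sum_jc_j\log N(\pi_jZ).
$$
Let $C=3+2\sum_jc_j$. We prove the following by descending induction on $i=J,\ldots,0$, where $\lambda=i/J$.

\smallskip
\emph{There is a non-decreasing function $F_i$ with the following property for every $D$ and all $R$ large in terms of $D$.
Suppose that $Z$ has complexity at most $D$, that $Z$ is regular if $i>0$, and that $E$ is $(\lambda,F_i(D))$-spread in $Z$. Then
\begin{equation}\label{claim}
\delta(E)\le\lambda\Delta(Z)+(1-\lambda)T+\frac{\log N(Z)}J+C(J-i+1)\rho,
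\end{equation}
where $T$ is the maximum of $\Delta(Z')$ over non-empty $Z'\subseteq Z$ of complexity at most $F_i(D)$.}
\smallskip

The hypotheses imply that
\begin{equation}\label{prob}
\mathbb P(\pi_jX\in Y)\le R^{2\rho}\bigl(N(Y)/N(\pi_jZ)\bigr)^\lambda
\end{equation}
whenever $Y$ is non-empty and $Z\cap\pi_j^{-1}Y$ has complexity at most $F_i(D)$.
For $i=0$ this is trivial.

Let $i=J$. Choose $F_J(D)\ge D$ so that \eqref{prob} applies when $Y$ is a point.
Then $H(\pi_jX)\ge\log N(\pi_jZ)-2\rho$. Also $H(X)\le\log N(Z)$, and \eqref{claim} follows.

Let $i<J$ and $\lambda'=\lambda+1/J$.
Apply Lemma~\ref{extract} with $\lambda'$ and $F_{i+1}$, remove the resulting subset from $E$, and repeat
until fewer than $R^{-\rho}\#E$ points are left.
We get a partition $E=E_0\sqcup E_1\sqcup\ldots$, where $E_0$ is what is left, and regular sets $Z_s\supseteq E_s$ for $s\ge1$.
The proportions $\theta_s=\#E_s/\#E$ satisfy $\theta_0<R^{-\rho}$ and
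\begin{equation}\label{proportion}
\log(1/\theta_s)\le\lambda'\bigl(\log N(Z)-\log N(Z_s)\bigr)+2\rho\quad\text{for }s\ge1.
\end{equation}
The sets $Z_s$ have complexity at most $D^\dagger$, which does not depend on $F_i$.
So we can choose $F_i(D)$ larger than $D^\dagger$, than $F_{i+1}(D^\dagger)$,
and than the complexity of every $Z\cap\pi_j^{-1}\pi_jZ_s$.

Let $X_s$ be uniform on $E_s$. Then $H(X)=\sum_s\theta_s(H(X_s)+\log(1/\theta_s))$.
The difference $H(\pi_jX)-\sum_s\theta_sH(\pi_jX_s)$ is the $\theta$-average of the relative entropies of $\pi_jX_s$ with respect to $\pi_jX$.
By Jensen's inequality, each of these is at least $-\log\mathbb P(\pi_jX\in\pi_jE_s)$. Therefore
\begin{equation}\label{average}
\delta(E)\le\sum_s\theta_s\Bigl(\delta(E_s)+\log(1/\theta_s)+\sum_jc_j\log\mathbb P(\pi_jX\in\pi_jE_s)\Bigr).
\end{equation}
For $s=0$ the expression in parentheses is at most $\log\#E=O(1)$.
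For $s\ge1$, by \eqref{proportion} and by \eqref{prob} with $Y=\pi_jZ_s$, it is at most
$$
\delta(E_s)+\lambda\bigl(\Delta(Z)-\Delta(Z_s)\bigr)+\frac{\log N(Z)-\log N(Z_s)}J+(C-1)\rho.
$$
The induction hypothesis gives
$$
\delta(E_s)\le\lambda'\Delta(Z_s)+(1-\lambda')T+\frac{\log N(Z_s)}J+C(J-i)\rho,
$$
and $\Delta(Z_s)\le T$. So for $s\ge1$ the expression in parentheses is at most the right side of \eqref{claim} minus $\rho$.
That right side is $O(1)$ in absolute value, so the term $s=0$ changes the bound for \eqref{average} by $O(R^{-\rho})\le\rho$.
This proves \eqref{claim}.

For $i=0$ every $E$ is spread, and we get $\delta(E)\le T+O(1/J)$, with a constant depending only on $d$ and the $c_j$.
Since $H(\pi_jX)\le\log\#\pi_jE$, it remains to take $J$ large in terms of $\eps$.
\end{proof}

\subsection{Localization to Boxes}\label{boxes}

The next lemma says that for most $x$ the approximate critical points of $x\cdot\Phi$ are mapped into a few boxes of small volume.
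No bound on the derivatives of $\Phi$ is assumed, and the constants do not depend on the size of its image.

\begin{lem}\label{gauss}
Let $U\subset\rr^d$ be an open set in a ball of radius $O(1)$,
and let $\Phi:U\rightarrow\rr^n$ be a $C^1$ map of bounded complexity with relatively compact image. Put
$$
\Sigma(x)=\{u\in U:\ |D\Phi(u)^Tx|\le1\}.
$$
There is a function $\omega\ge0$ with $\int_{\rr^n}\omega(x)\,dx\lesssim1$ such that, for every $x$ and every $\eta>0$,
the set $\Phi(\Sigma(x))$ is covered by $O(1)$ translates of a box of volume $\lesssim\omega(x)+\eta$.
\end{lem}

\begin{proof}
Fix $x$, and let $V=x\cdot\Phi(\Sigma(x))\subset\rr$.
Choose a section $\gamma:V\rightarrow\Sigma(x)$ of bounded complexity, so that $x\cdot\Phi(\gamma(t))=t$.
Differentiating, we get $|\gamma'(t)|\ge1$ almost everywhere.
The map $\gamma$ is injective and its image has length $O(1)$, hence $|V|\lesssim1$
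(this is Yomdin's quantitative Sard argument \cite{YC}).
As $V$ has $O(1)$ components, it is covered by $O(1)$ intervals of length $1$.
So $\Phi(\Sigma(x))$ is covered by $O(1)$ translates of
$$
G(x)=\bigl\{\Phi(u)-\Phi(u'):\ u,u'\in\Sigma(x),\ |x\cdot(\Phi(u)-\Phi(u'))|\le1\bigr\}.
$$
Let $\omega(x)$ be the supremum of $|\det(e_1,\ldots,e_n)|$ over $e_i\in G(x)$, and let $\omega(x)=0$ if $G(x)$ is empty.
In the closure of $G(x)$ choose successively $n$ vectors, each farthest from the span of the previous ones, and orthogonalize.
This shows that $G(x)$ lies in a box of volume $\lesssim\omega(x)+\eta$.

It remains to bound the integral of $\omega$.
On the set $\{\omega>0\}$ choose maps $u_i(x),u_i'(x)\in\Sigma(x)$ of bounded complexity, $i=1,\ldots,n$, such that
$$
e_i=\Phi(u_i)-\Phi(u_i')\quad\text{and}\quad b_i=x\cdot e_i
$$
satisfy $|b_i|\le1$ and $|\det(e_1,\ldots,e_n)|\ge\omega/2$.
By the chain rule, for almost every $x$ in this set,
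$$
e_i=\nabla b_i-(Du_i)^T\bigl(D\Phi(u_i)^Tx\bigr)+(Du_i')^T\bigl(D\Phi(u_i')^Tx\bigr).
$$
The vectors $D\Phi(u_i)^Tx$ and $D\Phi(u_i')^Tx$ have length at most $1$.
Thus $e_i$ is a linear combination, with coefficients in $[-1,1]$, of the gradients of $b_i$ and of the coordinates of $u_i$ and $u_i'$.
Expanding the determinant, we bound $\omega/2$ by a sum of $O(1)$ terms $|\det Dh|$,
where each $h$ is a map to $\rr^n$ of bounded complexity with image in a ball of radius $O(1)$.
The points of a fiber of $h$ at which $\det Dh\ne0$ are isolated, so there are $O(1)$ of them.
By the area formula, $\int|\det Dh|\,dx\lesssim1$.
\end{proof}

Let $m=k+1\ge2$. For a fixed $\tau\in\rr^n$ and bounded measurable sets $W_j\subset\rr^n$, put
$$
\Lambda(W_1,\ldots,W_m)=\bigl|\{\xi\in W_1\times\cdots\times W_k:\ \tau-\xi_1-\cdots-\xi_k\in W_m\}\bigr|.
$$

\begin{prop}\label{localization}
Let $P_1,\ldots,P_k\subset\rr^n$ be relatively compact cells of bounded complexity. Then
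$$
\frac{\Lambda(P_1,\ldots,P_k,W)^2}{|P_1|\cdots|P_k|\,|W|}\lesssim
\sup_{M,\,a_j}\frac{\Lambda\bigl(P_1\cap(a_1+M),\ldots,P_k\cap(a_k+M),W\bigr)}{|M|}
$$
for every bounded $W$ of positive measure, where $M$ ranges over all boxes.
\end{prop}

\begin{proof}
Let $\Phi_j$ parametrize $P_j$, and restrict it to an open set of full measure on which it is $C^1$.
Put $\Psi(u)=\sum_j\Phi_j(u_j)$ and $U=\Psi^{-1}(\tau-W)\subseteq(0,1)^{kn}$.
Since $\Phi_j$ multiplies volumes by $|P_j|$, we have to show that $|U|^2\lesssim|W|\,\Theta$, where
$$
\Theta=\sup_{M,\,a_j}\ |M|^{-1}\bigl|\{u\in U:\ \Phi_j(u_j)\in a_j+M\text{ for all }j\}\bigr|.
$$

Each $D\Phi_j$ is invertible, so $\mathcal J=\det(D\Psi\,D\Psi^T)^{1/2}$ is positive.
The fibers of $\Psi$ have dimension $kn-n$ and Hausdorff measure $O(1)$.
By the coarea formula, $\int_U\mathcal J\lesssim|W|$, and so by the Cauchy--Schwarz inequality
$$
|U|^2\lesssim|W|\int_U\mathcal J^{-1}du.
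$$
Up to a constant factor, $\mathcal J(u)^{-1}$ is the volume of the ellipsoid of those $x$ for which
$\sum_j|D\Phi_j(u_j)^Tx|^2\le1$.
Let $\Sigma_j(x)$ be the set of Lemma~\ref{gauss} for $\Phi_j$. By Fubini's theorem,
$$
\int_U\mathcal J^{-1}du\lesssim\int_{\rr^n}\bigl|U\cap(\Sigma_1(x)\times\cdots\times\Sigma_k(x))\bigr|\,dx.
$$
Translate the domains of the $\Phi_j$ to make them disjoint, and apply Lemma~\ref{gauss} to the resulting single map.
All the sets $\Phi_j(\Sigma_j(x))$ are then covered by $O(1)$ translates of the same box.
Letting $\eta\rightarrow0$, we see that the last integrand is $\lesssim\Theta\,\omega(x)$. Hence the integral is $\lesssim\Theta$.
\end{proof}

The same form $\Lambda$ occurs on both sides of Proposition~\ref{localization}, squared on the left and to the first power on the right.
This lets us absorb its unknown norm.

\begin{thm}\label{discrete}
Let $m\ge2$, let $\Omega_1,\ldots,\Omega_m\subseteq RQ\subset\rr^n$ be non-empty sets of bounded complexity, and let $1\le p_j\le2$. Put
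$$
K=\sup_M\ |M|^{-1}\prod_j\sup_aN\bigl(\Omega_j\cap(a+M)\bigr)^{1/p_j'},
$$
where $M$ ranges over boxes with all sides at least $1$.
If $g_j$ is a function on $\zz^n$ supported in $\Omega_j+Q$, then for every $\eps>0$,
$$
\|g_1*\cdots*g_m\|_{\ell^\infty}\lesssim R^\eps K\prod_j\|g_j\|_{\ell^{p_j}}.
$$
\end{thm}

\begin{proof}
We have $K\ge1$, so we may assume that $R$ is large.
Put $c_j=1/p_j\in[1/2,1]$, and let $L$ be the best constant in the inequality
\begin{equation}\label{restricted}
\one_{A_1}*\cdots*\one_{A_m}(\tau)\le L\prod_j(\#A_j)^{c_j}
\end{equation}
for $\tau\in\zz^n$ and $A_j\subseteq(\Omega_j+Q)\cap\zz^n$. It is finite and positive.
It suffices to show that $L\lesssim R^{3\eps}K$.
Indeed, a function $g_j$ of norm $1$ splits into $O(\log R)$ dyadic level sets and a remainder bounded by $R^{-mn}$,
and the remainders contribute $O(1)$.

Choose $\tau$ and non-empty $A_j$ with equality in \eqref{restricted}.
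On $(\rr^n)^k$, $k=m-1$, let $\pi_j(z)=z_j$ for $j\le k$ and $\pi_m(z)=z_1+\cdots+z_k$.
Let $E$ be the set of $z\in A_1\times\cdots\times A_k$ with $\tau-\pi_m(z)\in A_m$,
and define $Z$ in the same way with $\Omega_j+Q$ in place of $A_j$.
Theorem~\ref{testing} gives a set $Z'\subseteq Z$ of bounded complexity such that
\begin{equation}\label{lower}
L\prod_jN(Y_j)^{c_j}\lesssim R^\eps N(Z'),
\end{equation}
where $Y_j=\pi_jZ'$ for $j\le k$ and $Y_m=\tau-\pi_mZ'$. Note that $Y_j\subseteq\Omega_j+Q$ for all $j$.

We have
$$
1\le N(Z')\le|Z'+Q|\le\Lambda(Y_1+Q,\ldots,Y_k+Q,Y_m+kQ).
$$
Cover $Y_j+Q$, $j\le k$, by cells using Lemma~\ref{cells} with $A=kn$. The uncovered parts contribute $o(1)$ to $\Lambda$.
By Proposition~\ref{localization}, there are a box $M$ and points $a_j$ such that
\begin{equation}\label{upper}
N(Z')^2\lesssim R^\eps\,\frac{\Lambda(W_1,\ldots,W_m)}{|M|}\prod_jN(Y_j),
\end{equation}
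where $W_j=(Y_j+kQ)\cap(a_j+kM)$ and $a_m=\tau-a_1-\cdots-a_k$.

Let $\tilde M$ be the box obtained from $M$ by increasing to $1$ all sides shorter than $1$.
To each unit cube meeting $W_j$ assign a lattice point of $\Omega_j+Q$ at distance $O(1)$ from it.
Each point is assigned to $O(1)$ cubes.
Apply \eqref{restricted} to the resulting sets, at the $O(1)$ lattice points near $\tau$.
We find that the set measured by $\Lambda(W_1,\ldots,W_m)$ meets $\lesssim L\prod_jN(W_j)^{c_j}$ unit cubes of $(\rr^n)^k$.
It meets each of them in measure $\lesssim|M|/|\tilde M|$, because $W_1$ meets a unit cube in measure $\lesssim|M|/|\tilde M|$. Thus
$$
\frac{\Lambda(W_1,\ldots,W_m)}{|M|}\lesssim\frac L{|\tilde M|}\prod_jN(W_j)^{2c_j-1}N(W_j)^{1-c_j}.
$$
Both exponents are non-negative. In the first factor we use $N(W_j)\lesssim N(Y_j)$.
In the second we use $N(W_j)\lesssim\sup_aN(\Omega_j\cap(a+\tilde M))$, which holds because $W_j$ is within distance $O(1)$ of the part
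of $\Omega_j$ lying in $O(1)$ translates of $\tilde M$.
Then \eqref{upper} becomes
$$
N(Z')^2\lesssim R^\eps LK\prod_jN(Y_j)^{2c_j}.
$$
Together with \eqref{lower} this gives $L^2\lesssim R^{3\eps}LK$, as required.
\end{proof}

\section{Convolutions of Admissible Measures}\label{measures}

\subsection{Discretization}

In this section constants may depend on the measures, as described after Theorem~\ref{mainconv}.
The upper bounds to be proved are trivial for bounded $R$, so we assume that $R$ is large.
For $a\in\zz^n$ put $I_a=R^{-1}(a+[0,1)^n)$.

\begin{lem}\label{pieces}
Let $\mu$ be admissible and $\eps>0$. There are $O(R^\eps)$ pairs $(\Omega,s)$, where $s>0$ and
$\Omega$ is a set of bounded complexity in a ball of radius $O(R)$ about the origin, such that
\begin{enumerate}
\item every $a\in\zz^n$ with $\mu(I_a)>0$ satisfies $a\in\Omega$ and $\mu(I_a)\lesssim R^\eps s$ for some pair;
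\item $s\,N(\Omega\cap(a+M))\lesssim\mu[R^{-1}M]$ for every pair, every $a\in\rr^n$, and every box $M$ with all sides at least $1$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the notation of Definition~\ref{admissible}.
Apart from a set on which $|w|^\gamma\lesssim R^{-2n}$, the cube $[0,1]^d$ is a union of $O(R^{\eps/2})$ sets $U$ of bounded complexity
with two properties: $|w|^\gamma$ is comparable on $U$ to a constant $\kappa\lesssim1$,
and $|\Phi-\tilde\Phi|\le1/R$ on $U$ for some map $\tilde\Phi$ of bounded complexity.
In the semialgebraic case we take the dyadic level sets of $|w|$ above $2R^{-2n/\gamma}$.
In the smooth case we first cut $[0,1]^d$ into $O(R^{\eps/4})$ equal cubes,
and on each of them replace $\Phi$ and $w$ by Taylor polynomials of bounded degree, with errors at most $1/R$ and $R^{-2n/\gamma}$.
If $\gamma=0$, no level sets are needed.

For each $U$ put
$$
\psi(\xi)=\kappa\,v\bigl(\{t\in U:\ R\tilde\Phi(t)\in\xi+2Q\}\bigr).
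$$
This function has bounded complexity. By \eqref{volume}, $\psi(\xi)\lesssim\mu(R^{-1}(\xi+3Q))$,
and the contribution of $U$ to $\mu(I_a)$ is $\lesssim(\log R)^d\psi(a)+R^{-2n}$.
Take the non-empty sets $\Omega=\{s\le\psi<2s\}$ for all $U$ and all $s=2^iR^{-2n}$, $i\ge0$.
Add one more pair, in which $s=R^{-2n}$ and $\Omega$ is a cube of side $O(R)$ containing all $a$ with $\mu(I_a)>0$.
Then (i) holds.

For the level sets, (ii) follows by summing $s\lesssim\mu(R^{-1}(\xi+3Q))$ over one point $\xi$ of $\Omega\cap(a+M)$ from each unit cube that meets this set,
since $M+3Q$ is covered by $O(1)$ translates of $M$.
For the last pair, the left side of (ii) is $O(R^{-n})$, while the support of $\mu$ is covered by $O(R^n)$ translates of $R^{-1}M$.
\end{proof}

\subsection{Convolution and Restriction Estimates}

\begin{proof}[Proof of Theorem \ref{mainconv}]
Let $f_j=\one_{a_j+M}$, where $M$ has sides at least $1/R$.
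The convolution has integral $\prod_j\mu_j(a_j+M)$ and is supported in a set of measure $O(|M|)$.
H\"older's inequality gives $A(R)\gtrsim K(R)$.

For general $f_j$, put $F_j(a)=\int_{I_a}|f_j|\,d\mu_j$ and let $g_j(a)$ be the norm of $f_j\one_{I_a}$ in $L^{p_j}(\mu_j)$.
The absolute value of the convolution at $\xi$ is at most $R^n$ times the sum of $F_1*\cdots*F_k$
over the lattice points at distance $O(1)$ from $R\xi$. So its $L^r$ norm is
$$
\lesssim R^{n/r'}\|F_1*\cdots*F_k\|_{\ell^r}.
$$
By H\"older's inequality and Lemma~\ref{pieces}(i),
$$
F_j(a)\le\mu_j(I_a)^{1/p_j'}g_j(a)\lesssim R^\eps\sum_{(\Omega,s)}s^{1/p_j'}g_j(a)\one_\Omega(a).
$$
Fix one pair $(\Omega_j,s_j)$ for each $j$; there are $O(R^{k\eps})$ choices.
We estimate the $\ell^r$ norm by duality, applying Theorem~\ref{discrete} with $m=k+1$, with $p_m=r'\in[1,2]$,
and with a cube of side $O(R)$ as $\Omega_m$.
For a box $M$ with sides at least $1$ we have $N(a+M)^{1/r}\lesssim|M|^{1/r}$.
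By Lemma~\ref{pieces}(ii), the chosen pairs contribute
$$
\lesssim R^{(k+1)\eps}\,R^{n/r'}\sup_M\Bigl(|M|^{-1/r'}\prod_j\mu_j[R^{-1}M]^{1/p_j'}\Bigr)\prod_j\|g_j\|_{\ell^{p_j}}.
$$
This equals $R^{(k+1)\eps}K(R)\prod_j\|f_j\|_{L^{p_j}(\mu_j)}$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainrestr}]
(i) Write $q=2k$. Since $|\widehat{\varphi_R}|\gtrsim1$ on $B_R$, Plancherel's theorem gives
$$
\|\widehat{f\mu}\|_{L^q(B_R)}^k\lesssim\|f\mu*\cdots*f\mu*\varphi_R\|_{L^2}.
$$
Apply Theorem~\ref{mainconv} with $r=2$, in which case $K(R)=K_{p,q}(R)^k$.

(ii) Put $q_0=2\lceil1/\alpha\rceil$ and $\mu=\psi\sigma$, where $\psi\in C_c^\infty(S)$, $\psi\ge0$, and $\psi=1$ on $S_0$.
The support of $\psi$ is covered by finitely many embedded closed cubes, on each of which $\sigma$ is comparable to an admissible measure.
Since $\alpha\ge2/q_0$ and the boxes in \eqref{knapp} have volume at least $R^{-n}$,
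these measures have $K_{2,q_0}(R)\lesssim R^\eps$ for every $\eps>0$. By (i),
\begin{equation}\label{local}
\|\widehat{f\mu}\|_{L^{q_0}(B_R)}\lesssim R^\eps\|f\|_{L^2(\mu)}\quad\text{for every }\eps>0.
\end{equation}

We remove $R^\eps$ by Tomas's argument \cite{To}.
No non-constant affine function vanishes to infinite order along $S$ at a point of $S$.
Otherwise a box with sides $\delta,1,\ldots,1$ would have $\sigma[M]\gtrsim\delta^\beta$ for every $\beta>0$, and $\alpha$ would not be positive.
So $S$ has finite type, and hence $|\widehat\mu(x)|\lesssim(1+|x|)^{-b}$ for some $b>0$ \cite[Ch.~VIII, \S3.2, Thm.~2]{St}.

Let $1=\sum_{j\ge0}\chi_j$ be a smooth dyadic partition of unity on $\rr^n$, and put $T_jg=g*(\chi_j\widehat\mu)$.
The norm of $T_j$ from $L^1$ to $L^\infty$ is $O(2^{-bj})$.
Its norm from $L^{q_0'}$ to $L^{q_0}$ is $O(2^{\eps j})$ for every $\eps>0$.
Indeed, the kernel is supported in a ball of radius $O(2^j)$ and $q_0'\le q_0$,
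so it suffices to bound $\langle T_jg,h\rangle$ for $g$ and $h$ supported in a ball of radius $O(2^j)$.
Write $\chi_j$ as a superposition of characters with total weight $O(1)$, and absorb the characters into $g$ and $h$.
The bound then follows from the Cauchy--Schwarz inequality in $L^2(\mu)$ and the dual of \eqref{local}.
By interpolation, the norms of $T_j$ from $L^{q'}$ to $L^q$ are summable for every $q>q_0$.
So convolution with $\widehat\mu$, which is the extension operator composed with its adjoint, is bounded from $L^{q'}$ to $L^q$.
\end{proof}

\section{Further Examples of Knapp Bounds}\label{examples}

\subsection{The Graph of the Cross Product}

Let $\Gamma(a,b)=(a,b,a\times b)$ and $S=\Gamma((-1,1)^6)\subset\rr^9$.
Let $H_1,H_2,H_3$ be the Hessians of the coordinates of $a\times b$.
Every non-zero linear combination of them has rank $4$.
So the Fourier transform of a smooth measure on $S$ decays in general only like $|x|^{-2}$,
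and the Stein--Tomas argument \cite{BS} gives the range $q\ge5$.

\begin{prop}
Let $S_0\subset S$ be compact with non-empty interior.
The extension operator is bounded from $L^2(S_0)$ to $L^q(\rr^9)$ for $q>4$ and unbounded for $q<4$.
\end{prop}

\begin{proof}
A cap of radius $\delta$ has measure $\approx\delta^6$ and lies in a translate of a box of volume $\approx\delta^{12}$.
This excludes $q<4$ and shows that $\alpha\le1/2$. By Theorem~\ref{mainrestr}(ii), it suffices to show that $\alpha\ge1/2$.

We first claim that for $g\in\mathrm{SL}_6(\rr)$ the Gram determinant $G(g)$ of the three matrices $g^TH_sg$,
with respect to the Hilbert--Schmidt product, is at least $64$.
We use the convexity argument of Kempf and Ness, cf.~\cite{G}. For $h\in\mathrm{SL}_3(\rr)$ put
$$
F(g,h)=\sum_s\Bigl\|\sum_th_{st}\,g^TH_tg\Bigr\|^2.
$$
If $X$ and $Y$ are symmetric and traceless, $F(e^{\theta X},e^{\theta Y})$ is a non-negative combination of exponentials in $\theta$, hence convex.
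Its derivative at $0$ vanishes, because $\sum_sH_s^2=2I$ and $\tr(H_sH_t)=4\delta_{st}$.
By the polar decomposition, $F\ge F(I,I)=12$. Since $\inf_hF(g,h)=3\,G(g)^{1/3}$, the claim follows.

Now let $|M|\le1$ and let $U\subset(-1,1)^6$ be the preimage of a translate of $M$.
By Lemma~\ref{cells} with $R=2/|M|$ and $A=1$, either $|U|\lesssim|M|$,
or $U$ contains a cell of bounded complexity and volume $V$ with $|U|\lesssim(\log R)^6V$.
Let $\Phi$ parametrize this cell.
A function of bounded complexity on $(0,1)^6$ with values $O(1)$ has variation $O(1)$ on every coordinate line,
so its first derivatives are $O(1)$ outside a set of small measure.
The same applies to these derivatives, truncated to the set where they are $O(1)$.
Hence there is a point at which all first and second derivatives of $\Gamma\circ\Phi$ lie in a bounded dilate of $M$.
At this point write $D\Phi=V^{1/6}g$ with $\det g=1$.
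Modulo the span of the first derivatives, $\partial_i\partial_j(\Gamma\circ\Phi)$ is the vector in $\{0\}\times\rr^3$
with coordinates $V^{1/3}(g^TH_sg)_{ij}$.
By the Cauchy--Binet formula, the six first derivatives together with some three second derivatives
have determinant $\gtrsim V^2G(g)^{1/2}$ in absolute value. So $V^2\lesssim|M|$, and $\alpha\ge1/2$.
\end{proof}

\subsection{Affine Measure on a Hypersurface}

Let $n\ge3$, let $\phi$ be a $C^\infty$ function on $[0,1]^{n-1}$, and let $\mu$ be the affine measure
$|\det D^2\phi|^{1/(n+1)}dt$ on its graph.
The affine Stein--Tomas conjecture, in its local form, asserts that $A_{2,q}(R)\lesssim R^\eps$ for $q=2(n+1)/(n-1)$;
see \cite{O3,L} for $n=3$.
By the Hausdorff--Young inequality, it would imply the following estimate.
We prove the estimate, but not the conjecture for $n\ge4$.

\begin{prop}
$\|f\mu*g\mu*\varphi_R\|_{L^{(n+1)/2}}\lesssim R^\eps\|f\|_{L^2(\mu)}\|g\|_{L^2(\mu)}$ for every $\eps>0$.
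\end{prop}

\begin{proof}
Put $\beta=(n-1)/(n+1)$. By Theorem~\ref{mainconv}, it suffices to show that
$\mu[M]\lesssim R^\eps|M|^\beta$ for boxes with sides at least $1/R$.
For a polynomial $\phi$ of bounded degree this holds without $R^\eps$, by the following argument from \cite{O1}.
Map the given translate of $M$ affinely onto a unit cube. This divides affine measure by $|M|^\beta$.
The new affine measure is $|\kappa|^{1/(n+1)}d\sigma$, where $\kappa$ is the Gaussian curvature.
Inside the cube, both the area and $\int|\kappa|\,d\sigma$ are $O(1)$, the latter because the Gauss map has bounded complexity.
H\"older's inequality gives the bound.

For a smooth $\phi$, cut the domain into $O(R^\eps)$ cubes and replace $\phi$ on each of them by a Taylor polynomial of large bounded degree.
This moves the graph by at most $1/R$ and changes the density by at most $R^{-n}\le|M|^\beta$.
\end{proof}

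\subsection{Growth Exponents}

\begin{exam}\rm
Let $\mu$ be the push-forward of $dt$ under a bounded semialgebraic map $\Phi$, let $q$ be even, and let $p\in(1,2]$ be rational.
Then $A_{p,q}(R)=R^{\kappa+o(1)}$ for a rational number $\kappa$.
Indeed, by \eqref{volume}, $K_{p,q}(R)$ agrees up to a power of $\log R$ with
$$
\sup_{M,\,a}\ v\bigl(\Phi^{-1}(a+M)\bigr)^{1/p'}|M|^{-1/q},
$$
where $M$ has sides at least $1/R$.
This is a positive semialgebraic function of $R$, so it is asymptotic to $cR^\kappa$ with $\kappa$ rational.
If $\Phi$ is defined over the real algebraic numbers, $\kappa$ can be computed by quantifier elimination.
\end{exam}

\begin{rem}\rm
The assumption $p\le2$ in Theorem~\ref{mainrestr}(i) cannot be weakened.
Let $\mu$ be arc length on the unit circle, let $q=2$, and let $p>2$. The function $f=1$ gives $A_{p,2}(R)\gtrsim R^{1/2}$.
A box with sides at least $1/R$ and $\mu[M]=l$ has volume $\gtrsim\max\{l/R,\,l^3\}$.
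Hence $K_{p,2}(R)\lesssim R^{1/4+1/(2p)}$, which is smaller by a power of $R$.
\end{rem}

\end{document}
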